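\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\pd}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Long-time behavior of a falling body]{Long-time behavior for the two-dimensional fall of a rigid body in a viscous fluid}
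\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a rigid body falling under gravity in a viscous incompressible fluid which fills the plane. Because of the Stokes paradox, neither the energy balance nor the linearized equations bound its speed. We first prove that, for any shape and any weight, the mean settling speed is asymptotically bounded above and below by positive constants that do not depend on the initial state, and that it obeys Lamb's law when the weight is small. We then prove that, for a disk of small weight, every finite-energy solution converges to the steady fall given by the Finn--Smith flow. No smallness or localization is assumed on the initial data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider a homogeneous rigid body which moves under gravity in a viscous incompressible fluid filling $\R^2$. Units are chosen so that the fluid has density and viscosity $1$, and so that the body initially occupies a smooth simply connected domain $\cS_0$, contained in the unit disk $B$, whose center of mass is the origin. The body has density $\rho>0$, mass $m=\rho|\cS_0|$ and moment of inertia $\mathcal J=\rho\int_{\cS_0}|x|^2$. Gravity and buoyancy exert no torque and add up to a constant force $fe_1$, with $f>0$. Thus $x_1$ increases in the direction of the fall, and $f$ is the dimensionless effective weight.

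Let $h(t)$ be the position of the center of mass, $\ell=h'$ its velocity and $\omega$ the angular velocity. In the frame translating with $h(t)$, the body occupies the domain $\cS(t)\subset B$ obtained by rotating $\cS_0$ through the angle $\int_0^t\omega$, and the equations read
\begin{align}
\pd_tu+(u-\ell)\cdot\nabla u-\Delta u+\nabla p=0,\quad \div u&=0 &&\text{in }\R^2\setminus\overline{\cS(t)},\label{NS1}\\
u&=\ell+\omega x^\perp &&\text{on }\pd\cS(t),\label{NS2}\\
m\ell'=-\int_{\pd\cS(t)}\Sigma n\,{\rm d}s+fe_1,\qquad \mathcal J\omega'&=-\int_{\pd\cS(t)}x^\perp\cdot\Sigma n\,{\rm d}s.\label{NS3}
\end{align}
Here $\Sigma=-p\,{\rm Id}+\nabla u+(\nabla u)^\top$, the normal $n$ points out of the fluid, and $x^\perp=(-x_2,x_1)$. We extend $u$ by $\ell+\omega x^\perp$ in $\cS(t)$ and take $h(0)=0$.

By a \emph{solution} we mean a global strong solution with finite energy, so that
\begin{equation}\label{reg}
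u\in C([0,\infty);H^1(\R^2))\cap H^1_{\rm loc}([0,\infty);L^2(\R^2)),\qquad \ell,\omega\in H^1_{\rm loc}([0,\infty)).
\end{equation}
Such solutions are constructed for all compatible $H^1$ data in \cite{TT} for a disk and in \cite{CT} for a general body. The constant force is a bounded source term which does not affect these constructions. For a disk, the weak solution issued from any compatible $L^2$ datum is strong after any positive time, so our results apply to it as well. Denoting by $E$ the total kinetic energy, we have
\begin{equation}\label{energy}
E(t)+\int_0^t\!\int_{\R^2}|\nabla u|^2=E(0)+f\,h_1(t).
\end{equation}
\emph{The question addressed here is whether the body reaches a terminal velocity.}

\bigskip

Without gravity, the long-time behavior of a disk was studied by S.~Ervedoza, M.~Hillairet and C.~Lacave \cite{EHL}. They obtained $L^p$--$L^q$ estimates for the linearized system and decay rates for small solutions of the nonlinear one. G.~Ferriere and M.~Hillairet \cite{FH} removed the smallness assumption. With gravity, long-time results are available in bounded containers \cite{FN,BFRZ}. In $\R^3$, steady falls were constructed by H.~F.~Weinberger \cite{Weinberger} and D.~Serre \cite{Serre}. G.~P.~Galdi \cite{Galdi} proved the return to rest under small forces that vanish at infinity in time, and singled out the case of a constant weight as an open problem.

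The planar problem has an additional difficulty. In three dimensions $|\ell|$ is controlled by $\|\nabla u\|_{L^2}$, so that \eqref{energy} bounds the mean speed. In two dimensions this control fails by a logarithm, and the failure is real for the linearized system. Indeed, by \cite[Theorem 1.2]{EHL} a localized momentum $\mathcal M$ gives the disk the velocity $\mathcal M/(8\pi t)$, so a steady supply of momentum makes the velocity grow like $\log t$. This is the time-dependent form of the Stokes paradox. A finite terminal speed can only come from the convective terms.

For steady flows this mechanism is well understood. Using Oseen's equations, H.~Lamb \cite{Lamb} found that a disk moving at a small speed $\lambda$ feels a drag close to $4\pi\lambda/|\log\lambda|$. R.~Finn and D.~R.~Smith \cite{FS} constructed the corresponding Navier--Stokes flow $u_\lambda$, and M.~Korobkov and X.~Ren \cite{KR} proved its uniqueness among flows with finite Dirichlet integral. The closest dynamical result is due to Y.~Maekawa \cite{Maekawa}: when the velocity of the obstacle is \emph{prescribed}, $u_\lambda$ is stable under \emph{small and well-localized} perturbations. This does not cover a fluid initially at rest, because the wake of $u_\lambda$ has infinite energy. For the attainability of steady flows under a prescribed motion in $\R^3$, see \cite{GHS,HM}. We are not aware of any earlier result on the long-time behavior of \eqref{NS1}--\eqref{NS3} with $f\neq0$.

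\bigskip

For small $f$, we define Lamb's speed by
\[
\lambda_*=\frac{f\,|\log f|}{4\pi}.
\]
Our first result shows that the nonlinearity resolves the Stokes paradox for every body and every weight.

\begin{theorem}\label{thm1}
Let the body $(\cS_0,\rho)$ be arbitrary.

$\bullet$ For every $f>0$ there exist $0<c_f\le C_f<\infty$, depending only on $f$ and on the body, such that every solution of \eqref{NS1}--\eqref{NS3} satisfies
\begin{equation}\label{mean}
c_f\le\liminf_{t\to\infty}\frac{h_1(t)}t\le\limsup_{t\to\infty}\frac{h_1(t)}t\le C_f .
\end{equation}

$\bullet$ There exist $f_0>0$ and $C$, depending only on the body, such that for $0<f\le f_0$ every solution satisfies
\begin{equation}\label{lamb}
\limsup_{t\to\infty}\Big|\frac{h(t)}t-\lambda_*e_1\Big|\le\frac{C\lambda_*}{|\log f|^{1/2}} .
\end{equation}
\end{theorem}

For a disk we determine the long-time behavior completely. The flows $u_\lambda$, $0<\lambda<\lambda_0$, are recalled in Section \ref{sec steady}. Such a flow is a steady solution of \eqref{NS1}--\eqref{NS3}, with $\ell=\lambda e_1$ and $\omega=0$, exactly when its drag equals $f$.

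\begin{theorem}\label{thm2}
Let $\cS_0=B$ and $\rho>0$. There exists $f_0>0$ such that, for $0<f\le f_0$, there is a unique $\lambda\in(0,\lambda_0)$ for which $u_\lambda$ has drag $f$. It satisfies $\lambda=\lambda_*(1+O(|\log f|^{-1/2}))$. Every solution of \eqref{NS1}--\eqref{NS3} converges to this steady fall: as $t\to\infty$,
\begin{equation}\label{conv}
\ell(t)\to\lambda e_1,\qquad\omega(t)\to0,\qquad\int_{\R^2}\frac{|u(t,x)-u_\lambda(x)|^2}{(1+|x|)^{7/4}}\,{\rm d}x\to0 .
\end{equation}
Moreover, for every $s>0$,
\begin{equation}\label{conv2}
\int_0^\infty\Big(|\ell(t)-\lambda e_1|^2+\omega(t)^2+\|u(t)-u_\lambda\|_{H^1(B_s)}^2\Big)\,{\rm d}t<\infty .
\end{equation}
\end{theorem}

We emphasize that $f_0$ does not depend on the solution. The theorem applies to a disk released from rest, but also to a disk caught in arbitrarily strong vortices. By \eqref{conv2}, $h(t)=\lambda te_1+o(\sqrt t)$. The convergence cannot hold in the energy norm, since $u(t)\in L^2$ and $u_\lambda\notin L^2$.

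The proofs use no semigroup estimate. We replace the velocity by a scalar unknown $\theta$ which has the same $L^2$ norm, but whose value at a point depends only on the vorticity located \emph{ahead} of that point, that is, at larger $x_1$. The energy of $\theta$ can be localized with weights that decay behind the body, and no pressure term appears. We obtain in this way a single weighted energy identity, which we use twice.

First, we show that energy cannot overtake a front which stays ahead of the body and moves at a sufficient speed: the energy located ahead of the front, or at distance less than $R$ behind it, is $O(fR)$. For small $f$, the body eventually catches up with the front and stays close to it. From then on the initial energy, however large, has been left behind. Second, we apply the identity to $u-u_\lambda$. The motion of the front produces a Hardy-type term which absorbs the scale-critical interaction with the wake.

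The unknown $\theta$ is a Cartesian analogue of the radial unknown $\pd_r\Psi+\Psi/r$ introduced in \cite{EHL}. The underlying factorization of the Laplacian also appears in P.~Wittwer's approach to steady wakes \cite{Wittwer}. Weights which turn transport into damping go back to \cite{Sattinger}, and the simultaneous control of the energy at all scales is in the spirit of \cite{BKT}.

\bigskip

Section \ref{sec2} contains the preliminary results, and Section \ref{sec3} the weighted energy identity. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec4} and \ref{sec5}. Section \ref{sec6} lists some open problems, and Appendix \ref{app} contains the estimates on the steady wake.

\bigskip

{\bf Notations.} We write $a\les b$ if $a\le Cb$ with $C$ depending only on the body $(\cS_0,\rho)$, and $a\approx b$ if $a\les b\les a$. The disk of radius $s$ centered at $0$ is $B_s$. We set $\jb x=(1+|x|^2)^{1/2}$, $\nabla^\perp=(-\pd_2,\pd_1)$ and $\curl u=\pd_1u_2-\pd_2u_1$. The Leray projector of $\R^2$ is $\Pp$. Unless otherwise specified, integrals are over $\R^2$, and
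\[
\|g\|^2=\int|g|^2,\qquad\|g\|_\mu^2=\int\mu|g|^2,\qquad\tn g^2=\int\jb x^{-7/4}|g|^2 .
\]
For a weight $\psi$ depending on $x_1$, and possibly on $t$, we write $\psi'=\pd_1\psi$ and $\psi_0=\psi|_{x_1=0}$.

\section{Preliminary results}\label{sec2}

\subsection{Weak formulation and a logarithmic test field}

Let $\cV(t)$ be the space of divergence-free fields $Y\in H^1(\R^2)$ which coincide on $\cS(t)$ with a rigid motion $\ell_Y+\omega_Yx^\perp$. Note that $\ell_Y$ is the mean of $Y$ over $\cS(t)$. We set
\[
(v,Y)=\int v\cdot Y+(\rho-1)\int_{\cS(t)}v\cdot Y,
\]
so that $E=\frac12(u,u)$. On $\cS(t)$ we have $\pd_tu=\ell'+\omega'x^\perp$ and $(u-\ell)\cdot\nabla u=-\omega^2x$, and the latter field is orthogonal to rigid motions. Hence, for a.e.\ $t$ and all $Y\in\cV(t)$,
\begin{equation}\label{weak}
(\pd_tu,Y)+\int\nabla u:\nabla Y+\int\big((u-\ell)\cdot\nabla u\big)\cdot Y=fe_1\cdot\ell_Y .
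\end{equation}
The only properties of solutions used below are \eqref{reg} and \eqref{weak}.

\begin{lemma}\label{lem log}
Let $R\ge8$ and let $e$ be a unit vector. There is a divergence-free field $L_e\in C_c^\infty(B_R)$, equal to $e$ on $B$, with the following property. Let $u\in H^1(B_R)$ be divergence-free and rigid on $\cS(t)$, with translation velocity $\ell$. Let $\bar u$ be its mean on $\pd B_R$ and $d=\|\nabla u\|_{L^2(B_R)}$. Then
\begin{equation}\label{log1}
\Big|\int\nabla u:\nabla L_e+\int\big((u-\ell)\cdot\nabla u\big)\cdot L_e-\frac{4\pi}{\log R}(\ell-\bar u)\cdot e\Big|\les\frac d{\log R}+\frac{Rd^2}{\sqrt{\log R}},
\end{equation}
\begin{equation}\label{log2}
|\ell-\bar u|\les d\sqrt{\log R},\qquad|\bar u|\les d+\frac{\|u\|_{L^2(B_R)}}R,\qquad|(u,L_e)|\les\frac{R\,\|u\|_{L^2(B_R)}}{\log R}.
\end{equation}
\end{lemma}

\begin{proof}
By rotation we may take $e=e_1$. Choose a smooth function $g$ of $r=|x|$, equal to $1$ near $[0,1]$, to $\log(R/r)/\log R$ on $[2,R/2]$ and to $0$ near $[R,\infty)$, with $r|g'|+r^2|g''|\les1/\log R$. Set $L_e=-\nabla^\perp(x_2g)$. Then $\|L_e\|\les R/\log R$ and $\|L_e\|_{L^4}\les R^{1/2}/\log R$.

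The trace and Poincar\'e inequalities give \eqref{log2}, together with $\|u-\ell\|_{L^4(B_R)}\les d\sqrt{R\log R}$. This bounds the nonlinear term in \eqref{log1}. Next, $\curl L_e$ equals $2x_2/(r^2\log R)$ for $2<r<R/2$, and is $O(1/(r\log R))$ on the two remaining annuli. Therefore
\[
\int\nabla u:\nabla L_e=\int\curl u\,\curl L_e=\frac2{\log R}\int_{1<r<R}\frac{x_2}{r^2}\curl u+O\Big(\frac d{\log R}\Big).
\]
Since $\div u=0$, the function $\pd_ru_1+(x_2/r)\curl u$ has zero mean on circles centered at $0$. The last integral is thus $2\pi$ times the difference between the means of $u_1$ on $\pd B$ and on $\pd B_R$. The first mean is $\ell_1+O(d)$, and \eqref{log1} follows.
\end{proof}

\subsection{A scalar unknown}

Let $H$ be the Hilbert transform in the variable $x_2$, and $\Lambda=H\pd_2=|\pd_2|$, so that $\Delta=(\pd_1-\Lambda)(\pd_1+\Lambda)$. For a scalar function $\theta$ we define
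\[
T\theta=\nabla^\perp(\pd_1+\Lambda)^{-1}\theta=\Pp\,(H\theta,\theta).
\]

\begin{lemma}\label{lem T}
The operator $T$ has the following properties.
\begin{itemize}
\item[(i)] It commutes with derivatives, is bounded on $L^4$, and satisfies $T^*T={\rm Id}$ and $TT^*=\Pp$. In particular it is an isometry on $L^2$. Moreover $\curl T\theta=(\pd_1-\Lambda)\theta$ and $(\pd_1+\Lambda)T\theta=\nabla^\perp\theta$.
\item[(ii)] Its convolution kernel is supported in $\{x_1\ge0\}$ and is $O(|x|^{-2})$ away from the origin. On $\{x_1>0\}$ the kernel is smooth, with gradient $O(|x|^{-3})$.
\item[(iii)] If $\kappa(x_1)\ge0$ is nonincreasing, then $\|T\theta\|_\kappa\le\|\theta\|_\kappa$.
\item[(iv)] If $\mu(x)\les\mu(y)\max(|x|/|y|,|y|/|x|)^{7/4}$ for all $x,y$, then $T$ and $T^*$ are bounded for the norm $\|\cdot\|_\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
The symbol of $T$ is $(-i\xi_2,i\xi_1)/(i\xi_1+|\xi_2|)$, which is a unit vector. This and the boundedness of $H$ and $\Pp$ on $L^4$ give (i). The operator $(\pd_1+\Lambda)^{-1}$ is the convolution with the Poisson kernel $\max(x_1,0)/(\pi|x|^2)$, whence (ii). On $\{x_1<a\}$ we have $T\theta=T(1_{x_1<a}\theta)$. This proves (iii) for $\kappa=1_{x_1<a}$, and the general case follows by superposition.

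For (iv) we argue as in \cite{Stein}. By (i) and (ii), the norm of $T$ from $L^2(\{2^k<|x|<2^{k+1}\})$ to $L^2(\{2^j<|x|<2^{j+1}\})$ is $O(2^{-|j-k|})$. The weight costs a factor $O(2^{7|j-k|/8})$, and the product is summable in $j-k$. The same argument applies to $T^*$.
\end{proof}

Let $\cE$ be the space of divergence-free fields $w\in L^4(\R^2)$ with $\nabla w\in L^2(\R^2)$. To $w\in\cE$ we associate
\[
\theta=T^*w=w_2-Hw_1,\qquad\text{so that}\qquad w=T\theta,\quad\|\nabla\theta\|=\|\nabla w\| .
\]
For $v,w,Y\in\cE$, a cut-off argument justifies the usual identity $\int(v\cdot\nabla w)\cdot Y=-\int(v\cdot\nabla Y)\cdot w$.

\subsection{The steady fall of a disk}\label{sec steady}

A disk translating with velocity $\lambda e_1$ leads to the problem
\begin{equation}\label{steady}
(u-\lambda e_1)\cdot\nabla u-\Delta u+\nabla p=0,\quad\div u=0\ \text{ in }\R^2\setminus\overline B,\qquad u|_{\pd B}=\lambda e_1,\quad\lim_{|x|\to\infty}u=0 .
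\end{equation}
We rely on the following known result. Existence and the pointwise bound are due to Finn and Smith \cite{FS}. For uniqueness and the bound on the Dirichlet integral we refer to \cite{KR}.

\begin{theorem}[\cite{FS,KR}]\label{thm FS}
There is $\lambda_0>0$ such that, for $0<\lambda<\lambda_0$, problem \eqref{steady} has a unique solution $u_\lambda$ with finite Dirichlet integral. It is smooth and satisfies
\[
\int_{\R^2\setminus B}|\nabla u_\lambda|^2\les\frac{\lambda^2}{|\log\lambda|},\qquad
|u_\lambda(x)|\les\frac{\lambda}{|\log\lambda|}\times\begin{cases}\log\big(2/(\lambda|x|)\big)&\text{if }\lambda|x|\le1,\\ (\lambda|x|)^{-1/2}&\text{if }\lambda|x|\ge1.\end{cases}
\]
\end{theorem}

We extend $u_\lambda$ by $\lambda e_1$ in $B$. By uniqueness, it is symmetric with respect to the $x_1$-axis. The torque therefore vanishes, and $\int_{\pd B}\Sigma n\,{\rm d}s=\mathfrak f(\lambda)e_1$, where $\mathfrak f(\lambda)$ is the drag. The next proposition is proved in Appendix \ref{app}, after decreasing $\lambda_0$.

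\begin{proposition}\label{prop steady}
Let $0<\lambda<\lambda_0$ and $\eps=1/|\log\lambda|$.
\begin{itemize}
\item[(i)] The drag is continuous in $\lambda$, and $\mathfrak f(\lambda)=4\pi\eps\lambda\,(1+O(\sqrt\eps))$.
\item[(ii)] We have $|u_\lambda(x)|\les\eps\lambda(\lambda|x|)^{-1/2}$ on $\R^2$, and $|u_\lambda(x)|\les\eps\lambda(\lambda|x|)^{-7/8}$ if $x_1\ge-|x|/2$.
\item[(iii)] The field $u_\lambda$ belongs to $\cE$, and $\theta_\lambda=T^*u_\lambda$ satisfies
\[
\int_\R\theta_\lambda(x_1,x_2)^2\,{\rm d}x_2\les\eps^2\lambda\times\begin{cases}\jb{\lambda x_1}^{-3/8}&\text{if }x_1\le0,\\ e^{-\lambda x_1/2}&\text{if }x_1\ge0.\end{cases}
\]
\end{itemize}
\end{proposition}

Since $u_\lambda\in\cE$, it satisfies \eqref{weak} with $f=\mathfrak f(\lambda)$ for all $Y\in\cV(t)$, by density of compactly supported test fields.

\section{A weighted energy identity}\label{sec3}

\subsection{The nonlinear term}

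We begin with a weight having a single transition. The point of the next lemma is that the field far behind the transition enters only through the constant $\delta$.

\begin{lemma}\label{lem step}
Let $R\ge1$ and $b\in\R$. Let $\psi(x_1)$ be Lipschitz, equal to $0$ for $x_1\le b-R$ and constant for $x_1\ge b$, with $|\psi'|\le1/R$. Let $w\in\cE$ be such that $\theta=T^*w$ satisfies
\begin{equation}\label{morrey}
\int_{\{x_1>b-s\}}\theta^2\le\delta s\qquad\text{for all }s\ge R .
\end{equation}
Set $\Pi=\{x_1>b-3R\}$ and
\[
A=\frac1R\int_\Pi\Big(1+\frac{(x_1-b)_+}R\Big)^{-3/2}\theta^2,\qquad\cN_\psi(w)=\int(w\cdot\nabla w)\cdot T(\psi\theta).
\]
Then
\begin{equation}\label{step}
|\cN_\psi(w)|\les(A/R)^{1/2}\|\theta\|_{L^4(\Pi)}^2+(\delta/R)^{1/2}A .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $b=0$. Multiplying by a smooth function of $x_1/R$, we write $\theta=\theta^++\theta^-$, with $\theta^+=0$ for $x_1<-3R$ and $\theta^-=0$ for $x_1>-2R$. Set $v=T\theta^+\in H^1$, $U=T\theta^-$ and $Z=T(\psi\theta)=T(\psi\theta^+)$.

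The field $Z$ is supported in $\{x_1\ge-R\}$. There $\curl U=(\pd_1-\Lambda)\theta^-=0$, so $U\cdot\nabla U$ is a gradient and does not contribute to $\cN_\psi(w)$. Lemma \ref{lem T}(ii), the Cauchy--Schwarz inequality on the strips $\{-2s<y_1\le-s\}$, and \eqref{morrey} give, for $x_1\ge-R$ and $k=0,1$,
\begin{equation}\label{estU}
|\nabla^kU(x)|\les\sum_{s=2R,4R,\dots}\frac{\sqrt{\delta s}}{(s+(x_1)_+)^{1+k}}\les\frac{\sqrt\delta}{(R+(x_1)_+)^{1/2+k}} .
\end{equation}

Next we write $Z=\psi v+\Gamma$. By Lemma \ref{lem T}(i), $(\pd_1+\Lambda)\Gamma=\psi'(\theta^+e_2-v)=:q$, that is, $\nabla^\perp\Gamma_i=Tq_i$. The field $q$ is supported in $\{-R\le x_1\le0\}$, and Lemma \ref{lem T}(iii) gives $\|v\|_{L^2(\{x_1<0\})}^2\les RA$. Hence $\|\nabla\Gamma\|\les\|q\|\les(A/R)^{1/2}$. Integrating by parts,
\[
\cN_\psi(w)=-\frac12\int\psi'(v_1+U_1)|v|^2-\int(v\cdot\nabla\Gamma)\cdot v-\int(U\cdot\nabla\Gamma)\cdot v+\int(v\cdot\nabla U)\cdot Z .
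\]

The terms which do not contain $U$ are $O((A/R)^{1/2}\|v\|_{L^4}^2)$, and $\|v\|_{L^4}\les\|\theta\|_{L^4(\Pi)}$. By \eqref{estU}, the term containing $U_1$ is $O((\delta/R)^{1/2}A)$. So is the last term, by \eqref{estU} and Lemma \ref{lem T}(iii) with $\kappa=(R+(x_1)_+)^{-3/2}$.

For the remaining term, consider the strips $\Sigma_k=\{2^kR<x_1+2R\le2^{k+1}R\}$, $k\ge0$. On $\Sigma_k$,
\[
|U|\les2^{-k/2}(\delta/R)^{1/2},\qquad\|v\|_{L^2(\Sigma_k)}\les2^{3k/4}(RA)^{1/2},\qquad\|\nabla\Gamma\|_{L^2(\Sigma_k)}\les2^{-k/2}(A/R)^{1/2}.
\]
The second bound comes from Lemma \ref{lem T}(iii). For $k\ge2$, the third one follows from Schur's test: the integral of $|x-y|^{-2}$ over $x\in\Sigma_k$ is $O(1)$, and its integral over $\{-R\le y_1\le0\}$ is $O(2^{-k})$. The product of the three bounds is $2^{-k/4}(\delta/R)^{1/2}A$, which is summable in $k$.
\end{proof}

By Ladyzhenskaya's inequality in a half-plane, we also have
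\begin{equation}\label{lady}
\|\theta\|_{L^4(\Pi)}^2\les(\delta RD)^{1/2},\qquad\text{where }D=\int_\Pi|\nabla\theta|^2 .
\end{equation}

\subsection{Test fields adapted to the body}\label{sec test}

The natural multiplier $T(\psi\theta)$ is not rigid on the body and has to be corrected. Fix $\beta\in C_c^\infty(B)$ with $\int\beta=1$, and $\chi\in C_c^\infty(B_2)$ equal to $1$ near $\overline B$. For a divergence-free field $Y$, set $\bar Y=\int\beta Y$ and define $\zeta_Y$ and $QY$ by
\[
\nabla^\perp\zeta_Y=Y-\bar Y,\qquad\int\beta\zeta_Y=0,\qquad QY=-\nabla^\perp(\chi\zeta_Y).
\]
Then $QY$ is supported in $B_2$, $Y+QY=\bar Y$ on $B$, and $\|QY\|_{H^1}\les\|\nabla Y\|_{L^2(B_2)}$.

Let $w\in\cE$ be rigid on $\cS(t)$. Bogovskii's operator provides $z\in H_0^1(B_2)$, linear in $w$, such that
\[
\curl z=w\cdot\nabla^\perp\chi-\beta\int w\cdot\nabla^\perp\chi,\qquad\|z\|_{H^1}\les\|w\|_{L^2(B_2)}.
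\]
An integration by parts gives $\int w\cdot QY=\int(z-\chi w)\cdot(Y-\bar Y)$. Hence the field
\[
\xi=z-\chi w+\beta\Big((m-|\cS_0|)\ell_w-\int(z-\chi w)\Big)
\]
is supported in $\overline{B_2}$, satisfies $\|\xi\|_{H^k}\les\|w\|_{H^k(B_2)}$ for $k=0,1$, and
\begin{equation}\label{xi}
\int\xi\cdot Y=\int w\cdot QY+(m-|\cS_0|)\,\ell_w\cdot\bar Y\qquad\text{whenever }\div Y=0 .
\end{equation}
We set $\theta=T^*w$ and $\tau=T^*\xi$. By Lemma \ref{lem T}(ii), $\tau=0$ for $x_1>2$. Given a bounded Lipschitz weight $\psi(x_1)$, we define
\begin{align*}
Y_\psi&=T\big((\psi-\psi_0)(\theta+\tau)\big),\\
Z_\psi&=\psi_0w+Y_\psi+QY_\psi=T\big(\psi\theta+(\psi-\psi_0)\tau\big)+QY_\psi,\\
X_\psi&=\int\psi\theta^2+\int(\psi-\psi_0)(2\theta+\tau)\tau+(\rho-1)\psi_0\int_{\cS(t)}|w|^2 .
\end{align*}
On $\cS(t)$ we have $Z_\psi=\psi_0w+\bar Y_\psi$, so that $Z_\psi\in\cV(t)$ as soon as $\psi\theta\in H^1$. We shall see that $Z_\psi$ is the gradient of $\frac12X_\psi$.

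If $\psi$ vanishes on $\{x_1<2\}$, then so does $Y_\psi$. In that case all the corrections disappear: $Z_\psi=T(\psi\theta)$ and $X_\psi=\int\psi\theta^2$. In general, they are small when $\psi$ varies slowly.

\begin{lemma}\label{lem near}
Let $R\ge2$ and $|\psi|+R|\psi'|\les1$. Set
\[
\sigma=\jb{x/R}^{-7/4},\qquad\fn^2=\|\nabla\theta\|_\sigma^2+R^{-2}\|\theta\|_\sigma^2,\qquad N=R^{1/8}\fn .
\]
Then
\begin{gather}
\tn w+\|\xi\|+\|\jb x^{7/8}\tau\|\les\tn\theta\le\|\theta\|_\sigma,\qquad\tn\theta+\tn{\nabla w}+\|\xi\|_{H^1}+\|\jb x^{7/8}\nabla\tau\|\les N,\label{near1}\\
\|(\psi-\psi_0)\tau\|_{1/\sigma}\les R^{-7/8}\tn\theta,\qquad\|\nabla((\psi-\psi_0)\tau)\|_{1/\sigma}+\tn{\nabla Y_\psi}+\|QY_\psi\|_{H^1}\les R^{-7/8}N,\label{near2}\\
|\bar Y_\psi|\les R^{-1}\sqrt{\log R}\;\|\theta\|_\sigma .\label{near3}
\end{gather}
\end{lemma}

\begin{proof}
On $B_R$, Sobolev's embedding and scaling give
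\[
\int_{B_R}|x|^{-7/4}\theta^2\les R^{1/4}\int_{B_R}\big(|\nabla\theta|^2+R^{-2}\theta^2\big).
\]
Outside $B_R$ we have $\jb x^{-7/4}\les R^{-7/4}\sigma$. Hence $\tn\theta\les N$. The rest of \eqref{near1} follows from Lemma \ref{lem T}(iv) with $\mu=\jb x^{\pm7/4}$.

For \eqref{near2} we combine \eqref{near1}, Lemma \ref{lem T}(iv) and the inequality
\[
|\psi-\psi_0|\les\min(1,|x|/R)\les R^{-7/8}\jb x^{7/8}\sigma^{1/2}.
\]
For instance, $\tn{\nabla Y_\psi}\les R^{-1}\tn{\theta+\tau}+R^{-7/8}\|\nabla(\theta+\tau)\|_\sigma\les R^{-7/8}N$.

Finally, $\bar Y_\psi\cdot e_i=\int T^*(\beta e_i)(\psi-\psi_0)(\theta+\tau)$ and $|T^*(\beta e_i)|\les\jb x^{-2}$. Since $\|\min(1,|x|/R)\jb x^{-2}\|_{1/\sigma}\les R^{-1}\sqrt{\log R}$, we obtain \eqref{near3}.
\end{proof}

\subsection{The identity}

Let $u$ be a solution, with translation velocity $\ell$. In this subsection $w$ is either $u$ or, when the body is a disk, $u-u_\lambda$. In both cases $w(t)\in\cE$ is rigid on $\cS(t)$, $|\ell-\ell_w|\le1$, and
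\begin{equation}\label{eqw}
(\pd_tw,Y)+\int\nabla w:\nabla Y+\int\big((w-\ell)\cdot\nabla w\big)\cdot Y=F(Y)\qquad\text{for all }Y\in\cV(t),
\end{equation}
for a linear form $F$ which will be made explicit later.

For $\gamma\in\{\frac34,\frac32\}$, let $\Phi$ be defined by
\[
\Phi(-\infty)=0,\qquad\Phi'(s)=\begin{cases}(1-s)^{-1-\gamma}&\text{if }s\le0,\\(1+s)^{-5/4}&\text{if }s\ge0.\end{cases}
\]
Thus $\Phi(s)\approx\jb s^{-\gamma}$ for $s\le0$, and $\Phi\approx1$ for $s\ge0$. Let $a(t)$ be a locally absolutely continuous function. It is the position of a front in the inertial frame, and $b=a-h_1$ is its position relative to the body. Given $R,V,\delta>0$, we set
\[
\phi=\Phi\Big(\frac{x_1-b(t)}R\Big),\qquad\cD=\int\phi|\nabla\theta|^2+V\int\phi'\theta^2,\qquad\eta=\Big(\frac\delta V\Big)^{1/2}+\frac1{(VR)^{1/2}}+\frac{1+V}{R^{1/8}} .
\]
The integral $\int\phi\theta^2$ is finite; when $w=u-u_\lambda$ this follows from Proposition \ref{prop steady}(iii). We assume $R\ge2$, $\eta\le1$ and, on the time interval under consideration,
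\begin{equation}\label{H}
b\ge-R,\qquad|a'|\le V+|\ell|,\qquad\int_{\{x_1>b-s\}}\theta^2\le\delta s\quad\text{for all }s\ge R .
\end{equation}

\begin{proposition}\label{prop id}
Assume \eqref{H}. Let $\psi=\Psi((x_1-b(t))/R)$, where $\Psi\in C^1(\R)$, $\Psi(-\infty)=0$ and $|\Psi'|\les\Phi'$. Then, for a.e.\ $t$,
\begin{equation}\label{id}
\frac12\frac{\rm d}{{\rm d}t}X_\psi+\int\psi|\nabla\theta|^2+\frac{a'}2\int\psi'\theta^2=F(Z_\psi)+\cR,
\end{equation}
where
\begin{equation}\label{estR}
|\cR|\les\eta\,\cD\quad\text{if }\gamma=\tfrac34,\qquad\qquad|\cR|\les\eta\,\big(\cD+\phi_0\,\delta/R\big)\quad\text{if }\gamma=\tfrac32 .
\end{equation}
Moreover,
\begin{equation}\label{estY}
|\bar Y_\phi|\les\phi_0\Big(\frac{\delta\log R}R\Big)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
The proof has four steps.

\medskip
{\bf Step 1: expression of the remainder.} We take $Z=Z_\psi$ as a test field in \eqref{eqw}, and write $Y=Y_\psi$. Identity \eqref{xi}, differentiated in time with a frozen test field, gives
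\begin{align*}
(\pd_tw,Z)&=\int\pd_t\theta\,\big(\psi\theta+(\psi-\psi_0)\tau\big)+\int\pd_t\xi\cdot Y+(\rho-1)\psi_0\int_{\cS(t)}\pd_tw\cdot w .
\end{align*}
Here $\int\pd_t\xi\cdot Y=\int\pd_t\tau\,(\psi-\psi_0)(\theta+\tau)$, and the integral over $\cS(t)$ is half the derivative of $\int_{\cS(t)}|w|^2=|\cS_0||\ell_w|^2+\mathcal J\omega_w^2/\rho$. Since $\pd_t\psi=(\ell_1-a')\psi'$, we get
\[
(\pd_tw,Z)=\frac12\frac{\rm d}{{\rm d}t}X_\psi-\frac{\ell_1-a'}2X_{\psi'} .
\]
In the viscous and drift terms we use that $T$ is an isometry commuting with derivatives. The term $\frac12\ell_1\int\psi'\theta^2$ produced by the drift cancels the one contained in $X_{\psi'}$. We obtain \eqref{id} with
\[
\cR=-\int\psi'\theta\,\pd_1\theta+\cR_\psi,\qquad\cR_\psi=\cB_\psi-\int(w\cdot\nabla w)\cdot Z_\psi,
\]
\begin{align*}
\cB_\psi={}&\frac{\ell_1-a'}2\Big(X_{\psi'}-\int\psi'\theta^2\Big)-\int\nabla\theta\cdot\nabla\big((\psi-\psi_0)\tau\big)-\int\nabla w:\nabla QY\\
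&+\int(\ell\cdot\nabla\theta)(\psi-\psi_0)\tau+\int(\ell\cdot\nabla w)\cdot QY .
\end{align*}
As $\phi'\les\phi/R$, the first term of $\cR$ is $O((VR)^{-1/2}\cD)$. From now on $t$ is fixed. Note that $\cR_\psi$ is linear in $\psi$.

\medskip
{\bf Step 2: decomposition of the weight.} We split $\R$ into intervals $I_j=[b_j-R_j,b_j)$, whose lengths are $R,\frac98R,(\frac98)^2R,\dots$ on each side of $b$. Then $R+|x_1-b|\approx R_j$ on $[b_j-3R_j,b_j]$. Set
\[
c_j=(R_j/R)^{-\gamma}\ \text{ if $I_j$ lies to the left of $b$},\qquad c_j=(R_j/R)^{-1/4}\ \text{ otherwise}.
\]
We write $\psi=\sum c_j\psi_j$, with $\psi_j(-\infty)=0$ and $c_j\psi_j'=1_{I_j}\psi'$. By dominated convergence, $\cR_\psi=\sum c_j\cR_{\psi_j}$.

Up to harmless constants, $\psi_j$ and $w$ satisfy the assumptions of Lemma \ref{lem step} with parameters $b_j$, $R_j$, $\delta$. Let $\Pi_j$, $A_j$, $D_j$ be the corresponding quantities. Summing geometric series, we find
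\[
\sum c_j1_{\Pi_j}\les\phi,\qquad\sum\frac{c_j}{R_j}\Big(1+\frac{(x_1-b_j)_+}{R_j}\Big)^{-3/2}1_{\Pi_j}\les\phi' ,
\]
where the second bound uses $\frac14<\frac12$. Therefore
\begin{equation}\label{sum1}
\sum c_j\,(D_j+VA_j)\les\cD .
\end{equation}

We call $j$ \emph{near} if $b_j-R_j<2$, and \emph{far} otherwise. Since $b\ge-R$, a near index satisfies $|b|+|b_j|\les R_j$ and $c_j\approx(R_j/R)^{-\gamma}$. Let $\sigma_j$, $\fn_j$, $N_j$ be the quantities of Lemma \ref{lem near} for the radius $R_j$. By \eqref{H}, and since $\frac74>1$,
\begin{equation}\label{sum2}
\|\theta\|_{\sigma_j}^2\les\delta R_j\quad\text{for $j$ near},\qquad\qquad\sum_{\rm near}c_j\les(1+|b|/R)^{-\gamma}\les\phi_0 .
\end{equation}
For near indices, $\sigma_j\les\jb{(x_1-b)/R_j}^{-7/4}$. Since $\gamma<\frac74$, this gives $\sum_{\rm near}c_j\sigma_j\les\phi$. If $\gamma=\frac34$, it also gives
\[
\sum_{\rm near}c_jR_j^{-2}\sigma_j\les R^{-2}\jb{(x_1-b)/R}^{-7/4}\les\phi'/R\le V\phi'.
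\]
If $\gamma=\frac32$, we use \eqref{sum2} instead. Thus
\begin{equation}\label{sum3}
\sum_{\rm near}c_j\fn_j^2\les\cD\quad\text{if }\gamma=\tfrac34,\qquad\qquad\sum_{\rm near}c_j\fn_j^2\les\cD+\phi_0\,\delta/R\quad\text{if }\gamma=\tfrac32 .
\end{equation}

\medskip
{\bf Step 3: far indices.} The weight $\psi_j$ vanishes on $\{x_1<2\}$, so that $\bar Y_{\psi_j}=0$, $\cB_{\psi_j}=0$ and $\cR_{\psi_j}=-\cN_{\psi_j}(w)$. By \eqref{step} and \eqref{lady},
\[
|\cR_{\psi_j}|\les(\delta A_jD_j)^{1/2}+(\delta/R_j)^{1/2}A_j\les\eta\,(D_j+VA_j).
\]

\medskip
{\bf Step 4: near indices.} In this step we drop the index $j$. By \eqref{near1} and \eqref{sum2} we have $\tn\theta\les\sqrt{\delta R}$. In particular $|\ell|+|a'|\les1+V+\sqrt{\delta R}$. Since $|X_{\psi'}-\int\psi'\theta^2|\les R^{-1}\tn\theta^2$, Lemma \ref{lem near} yields
\begin{equation}\label{estB}
|\cB_\psi|\les\big(1+V+\sqrt{\delta R}\big)R^{-7/8}N^2 .
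\end{equation}

For the nonlinear term, set $\tilde w=T(\theta+\tau)=w+\Pp\xi\in\cE$, so that $Y=T(\psi(\theta+\tau))-\psi_0\tilde w$. Using $\int(w\cdot\nabla w)\cdot w=\int(\tilde w\cdot\nabla\tilde w)\cdot\tilde w=0$, we get
\[
\int(w\cdot\nabla w)\cdot Z=\cN_\psi(\tilde w)+\int(\tilde w\otimes\tilde w-w\otimes w):\nabla Y-\int w\otimes w:\nabla QY .
\]
By Ladyzhenskaya's inequality, $\|w\|_{L^4(B_3)}^2+\|\Pp\xi\|_{L^4}^2\les\tn\theta N$. Outside $B_3$ we have $|\Pp\xi|\les\tn\theta\,|x|^{-2}$. Hence
\[
\|\jb x^{7/8}(\tilde w\otimes\tilde w-w\otimes w)\|\les\tn\theta N\les\sqrt{\delta R}\,N,
\]
and by \eqref{near2} the last two integrals are bounded by the right-hand side of \eqref{estB}.

Since $\|\tau\|^2\les\delta R$, Lemma \ref{lem step} applies to $\tilde w$. The quantities involved satisfy
\[
\tilde A\les\min\big(\delta,\ A+N^2/R\big),\qquad\|\theta+\tau\|_{L^4(\Pi)}^2\les(\delta RD)^{1/2}+N^2 .
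\]
Therefore
\[
|\cN_\psi(\tilde w)|\les(\delta AD)^{1/2}+(\delta/R)^{1/2}\big(A+D+N^2\big).
\]
Now $N^2=R^{1/4}\fn^2$ and $\delta\le V$, so $(1+V+\sqrt{\delta R})R^{-5/8}\les(1+V)R^{-1/8}$. Restoring the index, and recalling that $R_j\ge R$, we have proved
\[
|\cR_{\psi_j}|\les\eta\,\big(D_j+VA_j+\fn_j^2\big).
\]
Together with Step 3, \eqref{sum1} and \eqref{sum3}, this gives \eqref{estR}. Finally, \eqref{estY} follows from \eqref{near3} and \eqref{sum2}, by summation over near indices.
\end{proof}

It remains to compare $X_\psi$ with the weighted energy of $\theta$.

\begin{lemma}\label{lem coer}
Assume \eqref{H}.
\begin{itemize}
\item[(i)] We have $\int\phi\theta^2\les X_\phi+C\delta R^{1/8}$ and $X_\phi\les\int\phi\theta^2+\delta R^{1/8}$, where $C$ depends only on the body.
\item[(ii)] If $|b|\le R$, $\psi=\jb{(x_1-b)/R}^{-7/4}$ and $R$ is large enough, then $X_\psi\approx\int\psi\theta^2$.
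\end{itemize}
\end{lemma}

\begin{proof}
Let $\psi\ge0$ be one of the two weights. On $B$ we have $w=T(1_{x_1<1}\theta)$. Writing $\psi_0^{1/2}=\psi^{1/2}-(\psi^{1/2}-\psi_0^{1/2})$ and using Lemma \ref{lem T}(i) and (iv), we obtain
\[
\psi_0^{1/2}\|w\|_{L^2(B)}\le\|\theta\|_\psi+CJ_1^{1/2},\qquad\text{where }J_1=\int_{\{x_1<1\}}\jb x^{-7/4}|\psi-\psi_0|\,\theta^2 .
\]
Let $J_2=|\int(\psi-\psi_0)(2\theta+\tau)\tau|$. Since $\rho>0$, it follows that
\[
c\int\psi\theta^2-C(J_1+J_2)\le X_\psi\le C\Big(\int\psi\theta^2+J_1+J_2\Big),\qquad\text{with }c>0.
\]
For a weight as in Lemma \ref{lem near}, we have $J_1\les R^{-1}\|\theta\|_\sigma^2$ and, by \eqref{near2}, $J_2\les R^{-7/8}\|\theta\|_\sigma^2$. In case (ii), $\sigma\les\psi$ and the result follows. In case (i), we decompose $\phi$ as in Step 2 above. Far indices do not contribute, and \eqref{sum2} gives $J_1+J_2\les\sum_{\rm near}c_j\,\delta R_j^{1/8}\les\delta R^{1/8}$.
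\end{proof}

We fix $\eta_0\in(0,1)$, depending only on the body, so small that for $\eta\le\eta_0$ the coefficient of $\cD$ in \eqref{estR} is at most $\frac18$ and Lemma \ref{lem coer}(ii) applies.

\section{The mean settling speed}\label{sec4}

In this section the body is arbitrary, $w=u$ and $\theta=T^*u$.

\subsection{The lower bound}

\begin{lemma}\label{lem lower}
For every $f>0$, every $R\ge8$ and every solution,
\[
\liminf_{t\to\infty}\frac{h_1(t)}t\gtrsim\Big(R+\frac1{f\log R}\Big)^{-1}=:v_R .
\]
\end{lemma}

\begin{proof}
We take $Y=L_{e_1}$ in \eqref{weak}. By Lemma \ref{lem log},
\[
f\le\frac{\rm d}{{\rm d}t}(u,L_{e_1})+\frac{C\|\nabla u\|}{\sqrt{\log R}}+CR\|\nabla u\|^2\le\frac{\rm d}{{\rm d}t}(u,L_{e_1})+\frac f2+\frac C{v_R}\|\nabla u\|^2 .
\]
We integrate in time and use \eqref{energy} and \eqref{log2}. This gives
\[
fh_1(t)\ge cfv_Rt+E(t)-C'E(t)^{1/2}-C',
\]
where $c>0$ depends only on the body and $C'$ is independent of $t$. The function $E-C'E^{1/2}$ is bounded from below, and the lemma follows.
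\end{proof}

\subsection{Confinement of the energy behind a front}

Given $V>0$ and $G_0\ge0$, we define
\[
G(t)=Vt+\max\Big(G_0,\ \max_{0\le s\le t}\big(h_1(s)-Vs\big)\Big).
\]
This is the smallest function which starts from $G_0$, satisfies $G'\ge V$, and stays ahead of the body. It is locally Lipschitz. We have $G'=V$ on $\{G>h_1\}$, and $G'=\ell_1$ a.e.\ on $\{G=h_1\}$.

\begin{proposition}\label{prop front}
There exist $M\ge2$ and $\eta_1>0$, depending only on the body, with the following property. Assume
\begin{equation}\label{param}
\frac fV+\frac1{VR_0}+\frac{1+V}{R_0^{1/8}}\le\eta_1,\qquad f\log R_0\le V^2R_0 .
\end{equation}
Then $\eta\le\eta_0$ for $\delta=3Mf$ and all $R\ge R_0$, and for every solution one can choose $G_0$ so that
\begin{equation}\label{front}
\int_{\{x_1>G(t)-h_1(t)-R\}}\theta(t)^2\le MfR\qquad\text{for all }t\ge0,\ R\ge R_0 .
\end{equation}
Moreover, if $G-h_1\le R_0$ on $[t_1,t_2]$, where $t_1\le t_2$, then
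\begin{equation}\label{local}
\sup_{[t_1,t_2]}\|u\|_{L^2(B_{R_0})}^2\les fR_0,\qquad\int_{t_1}^{t_2}\|\nabla u\|_{L^2(B_{R_0})}^2\les f\big(R_0+G(t_2)-G(t_1)\big).
\end{equation}
\end{proposition}

\begin{proof}
We take $\gamma=\frac32$ and $\delta=3Mf$. The constant $M$ is chosen at the end. Then $\eta_1$ is taken so small that, for all $R\ge R_0$,
\[
\eta\le\min(\eta_0,M^{-1/2}),\qquad R^{7/8}\ge M,\qquad R\ge3 .
\]
Until $M$ is chosen, implicit constants do not depend on it.

\medskip
{\bf Step 1: choice of $G_0$.} We choose $G_0$ so large that
\begin{equation}\label{init}
\int\Phi\Big(\frac{x_1-G_0+R}R\Big)\theta(0)^2\le fR\qquad\text{for all }R\ge R_0 .
\end{equation}
This is possible. Indeed, the inequality is trivial for $R\ge\Phi(+\infty)\|\theta(0)\|^2/f$, and on bounded sets of values of $R$ the integral tends to zero uniformly as $G_0\to\infty$. Set
\[
\Theta(t)=\sup_{R\ge R_0}\frac1R\int_{\{x_1>G(t)-h_1(t)-R\}}\theta(t)^2 .
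\]
This function is continuous because $\theta\in C([0,\infty);L^2)$, and $\Theta(0)\le f/\Phi(0)=\frac32f$. To prove \eqref{front}, it suffices to show that $\Theta\le Mf$ on $[0,t_*]$ implies $\Theta(t_*)\le\frac12Mf$.

\medskip
{\bf Step 2: a slower front.} Fix such a time $t_*$ and $R\ge R_0$, and set
\[
a(t)=\tfrac12\big(G(t)+G(t_*)\big)-R,\qquad0\le t\le t_* .
\]
Then $a\ge G-R$ and $V/2\le a'\le V+|\ell|$, so that \eqref{H} holds. We apply Proposition \ref{prop id} with $\psi=\phi$. Here
\[
F(Z_\phi)=f\big(\phi_0\ell_1+\bar Y_\phi\cdot e_1\big).
\]
By \eqref{estY} and \eqref{param}, $|\bar Y_\phi|\les\sqrt M\,V\phi_0$. Also $\eta\delta/R\les\sqrt MfV$. We obtain
\begin{equation}\label{diff}
\frac12\frac{\rm d}{{\rm d}t}X_\phi+\frac18\cD\le f\phi_0\ell_1+C\sqrt M\,fV\phi_0 .
\end{equation}

Since $\gamma>1$, the primitive $\hat\Phi(s)=\int_{-\infty}^s\Phi$ is finite. Recall that $\phi_0=\Phi((h_1-a)/R)$ and $h_1\le G$. Note also that $(G-a)'=a'$ and $G(t_*)-a(t_*)=R$. Hence
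\[
\int_0^{t_*}\phi_0a'\le\int_0^{t_*}\Phi\Big(\frac{G-a}R\Big)(G-a)'\le R\hat\Phi(1),\qquad\int_0^{t_*}\phi_0(\ell_1-a')\le R\hat\Phi(1).
\]
As $V\le2a'$, the time integral of the right-hand side of \eqref{diff} is at most $C\sqrt MfR$. No bound on the speed of the body has been used.

\medskip
{\bf Step 3: conclusion.} We have $a(0)\ge G_0-R$ and $\delta R^{1/8}\le3fR$. By \eqref{init} and Lemma \ref{lem coer}(i), $X_\phi(0)\les fR$. Integrating \eqref{diff} and using Lemma \ref{lem coer}(i) again, we get
\begin{equation}\label{concl}
\int\phi\,\theta(t_*)^2+\int_0^{t_*}\cD\le C\sqrt M\,fR .
\end{equation}
At time $t_*$, we have $\phi\ge\Phi(0)$ on $\{x_1>G-h_1-R\}$. Thus $\Theta(t_*)\le C\sqrt Mf$, which is at most $\frac12Mf$ for $M$ large. This proves \eqref{front}.

Finally, let $\sigma=\jb{x/R_0}^{-7/4}$ and assume $G-h_1\le R_0$ on $[t_1,t_2]$. By Lemma \ref{lem T}(iv) and \eqref{front},
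\[
\|u\|_{L^2(B_{R_0})}^2\les\|\theta\|_\sigma^2\les fR_0.
\]
Suppose first that $G(t_2)-G(t_1)\le R_0$, and take $t_*=t_2$, $R=R_0$. On $[t_1,t_2]$ we then have $b\le R_0$, hence $\sigma\les\phi$ and $\|\nabla u\|_{L^2(B_{R_0})}^2\les\|\nabla\theta\|_\sigma^2\les\cD$. So the second estimate in \eqref{local} follows from \eqref{concl}. The general case is obtained by subdividing $[t_1,t_2]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}\label{sec proof1}

\begin{proof}[Proof of \eqref{mean}]
The lower bound is Lemma \ref{lem lower} with $R=8$. For the upper bound, we take $V=3f/\eta_1$, and then $R_0$ so large that \eqref{param} holds. At almost every time, either $G'=V$, or $G=h_1$ and $G'=\ell_1$. In the second case, \eqref{local} gives $|\ell|\les\|u\|_{L^2(B)}\les\sqrt{fR_0}$. Therefore
\[
h_1(t)\le G(t)\le G_0+\big(V+C\sqrt{fR_0}\big)t.\qedhere
\]
\end{proof}

We now assume that $f$ is small, and set $\eps=1/|\log f|$. Thus $f=4\pi\eps\lambda_*$ and $\eps\log(1/\lambda_*)=1+O(\sqrt\eps)$. By Lemma \ref{lem lower} with $R=1/\lambda_*$, there is $c_0\in(0,\frac14]$, depending only on the body, such that $\liminf h_1(t)/t\ge2c_0\lambda_*$. We take
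\begin{equation}\label{choice}
V=c_0\lambda_*,\qquad R_0=K/\lambda_* .
\end{equation}
If $K\ge1$ is large enough, depending only on the body, then \eqref{param} holds for all small $f$. We fix such a $K$. The front is now slower than the body, which has the following consequence.

\begin{proposition}\label{prop lag}
If $f$ is small enough, then for every solution there is $t_0$ such that
\[
0\le G(t)-h_1(t)\le R_0\qquad\text{for all }t\ge t_0 .
\]
\end{proposition}

\begin{proof}
We first show that, on any interval $[t_1,t_2]$ where $G-h_1\le R_0$,
\begin{equation}\label{speed}
\big|h(t_2)-h(t_1)-\lambda_*(t_2-t_1)e_1\big|\les\sqrt\eps\,W,\qquad W=\lambda_*(t_2-t_1)+G(t_2)-G(t_1)+\frac1{\lambda_*}.
\end{equation}
We apply Lemma \ref{lem log} with $R=1/\lambda_*$. Taking $Y=L_e$ in \eqref{weak} and integrating in time gives
\begin{multline*}
\Big|\Big(h(t_2)-h(t_1)-\frac{f\log R}{4\pi}(t_2-t_1)e_1\Big)\cdot e\Big|\\
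\les R\sup_{[t_1,t_2]}\|u\|_{L^2(B_R)}+\int_{t_1}^{t_2}\Big(d+\frac{\|u\|_{L^2(B_R)}}R+R\sqrt{\log R}\;d^2\Big).
\end{multline*}
By \eqref{local}, $\|u\|_{L^2(B_R)}\les\sqrt\eps$ and $\int d^2\les\eps\lambda_*W$. The Cauchy--Schwarz inequality then gives $\int d\les\sqrt\eps\,W$. Hence the right-hand side is $O(\sqrt\eps\,W)$, and \eqref{speed} follows.

Since $h_1(t)-Vt\to\infty$, there is a time $t_0$ at which $G=h_1$. Suppose that $G-h_1$ later reaches the value $R_0$, for the first time at $t_3$. Let $t_1$ be the last time before $t_3$ at which $G=h_1$, and set $t_2=\min(t_3,t_1+\lambda_*^{-2})$. On $(t_1,t_2]$ we have $G>h_1$, hence $G'=V\le\lambda_*/4$. By \eqref{speed},
\[
0<G(t_2)-h_1(t_2)\le-\frac34\lambda_*(t_2-t_1)+\frac{C\sqrt\eps}{\lambda_*} .
\]
For small $\eps$, this excludes both $t_2=t_3$ and $t_2=t_1+\lambda_*^{-2}$, a contradiction.
\end{proof}

\begin{proof}[Proof of \eqref{lamb}]
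By Proposition \ref{prop lag}, \eqref{speed} holds on $[t_0,t]$ for every $t\ge t_0$, and $G(t)\le h_1(t)+R_0$. Thus
\[
|h(t)-\lambda_*te_1|\le C\sqrt\eps\,\big(\lambda_*t+|h(t)|\big)+C',
\]
with $C'$ independent of $t$. For small $\eps$, this implies \eqref{lamb}.
\end{proof}

\section{Convergence to the steady fall}\label{sec5}

In this section $\cS_0=B$, $f$ is small, and we keep the notations of Section \ref{sec proof1}.

\begin{proof}[Proof of Theorem \ref{thm2}]
By Proposition \ref{prop steady}(i), there is $\lambda\in(0,\lambda_0)$ with $\mathfrak f(\lambda)=f$, and any such $\lambda$ satisfies $\lambda=\lambda_*(1+O(\sqrt\eps))$. In particular $1/|\log\lambda|\approx\eps$. We prove \eqref{conv} and \eqref{conv2} for any such $\lambda$. Its uniqueness then follows from \eqref{conv}.

\medskip
{\bf Step 1: the equation for the difference.} Set $w=u-u_\lambda$ and $\theta=T^*w$, so that $\ell_w=\ell-\lambda e_1$. Subtracting the two weak formulations gives \eqref{eqw}, with
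\begin{equation}\label{F}
F(Z)=\int(u_\lambda\otimes w+w\otimes u_\lambda):\nabla Z+\int(\ell_w\cdot\nabla u_\lambda)\cdot Z .
\end{equation}
The last term accounts for the displacement of the wake caused by the free motion of the disk.

We apply the results of Section \ref{sec3} for $t\ge t_0$, with
\[
\gamma=\tfrac34,\qquad R=R_0,\qquad a=G,\qquad\delta=3Mf .
\]
By Proposition \ref{prop lag}, $0\le b\le R$. By Proposition \ref{prop steady}(iii),
\[
\int_{\{x_1>b-s\}}\theta_\lambda^2\les\eps^2\lambda s\les\eps fs\qquad\text{for }s\ge R.
\]
Together with \eqref{front}, this shows that \eqref{H} holds for small $f$. Let $\sigma$ and $\fn$ be as in Lemma \ref{lem near}. Since $|b|\le R$, we have $\sigma\les\phi$ and $\sigma\les R\phi'$, whence $\fn^2\les\cD$.

\medskip
{\bf Step 2: interaction with the wake.} Let $\psi$ be any weight as in Proposition \ref{prop id}. We claim that
\begin{equation}\label{estF}
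|F(Z_\psi)|\les\sqrt\eps\,\cD .
\end{equation}
Write $Z_\psi=Tg+QY_\psi$, with $g=\psi\theta+(\psi-\psi_0)\tau$. We have $|\psi|\les\phi$ and $(\psi')^2/\phi\les V\phi'$. Together with \eqref{near2} and $1/\phi\les1/\sigma$, this gives
\[
\|\nabla g\|_{1/\phi}+\|QY_\psi\|_{H^1}\les\cD^{1/2}.
\]
The weight $1/\phi$ is nonincreasing, so Lemma \ref{lem T}(iii) yields $\|\nabla Z_\psi\|_{1/\phi}\les\cD^{1/2}$.

By Proposition \ref{prop steady}(ii),
\[
\phi\,|u_\lambda|^2\les\eps^2\mu,\qquad\text{where }\mu(x)=\frac\lambda{|x|}\jb{\lambda x}^{-3/4}.
\]
Indeed, in the cone $\{x_1\le-|x|/2\}$ the factor $\jb{\lambda x}^{-3/4}$ is provided by $\phi$, and outside this cone it is provided by the faster decay of $u_\lambda$. Recall that $R\approx1/\lambda$. Outside $B_R$ we have $\mu\les R^{-2}\sigma$. On $B_R$, Sobolev's embedding and scaling give $\int_{B_R}\mu\theta^2\les\fn^2$. By Lemma \ref{lem T}(iv),
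\[
\int\phi\,|u_\lambda|^2|w|^2\les\eps^2\|\theta\|_\mu^2\les\eps^2\fn^2\les\eps^2\cD .
\]
Hence the first term in \eqref{F} is $O(\eps\cD)$.

For the second term, \eqref{log2} and Lemma \ref{lem T}(iv) give $|\ell_w|\les\sqrt{\log R}\;\fn\les\eps^{-1/2}\cD^{1/2}$. Since $T$ is an isometry commuting with derivatives,
\[
\int(\ell_w\cdot\nabla u_\lambda)\cdot Z_\psi=-\int\theta_\lambda\,\ell_w\cdot\nabla g-\int u_\lambda\cdot(\ell_w\cdot\nabla QY_\psi).
\]
By Proposition \ref{prop steady}, and because $\frac34+\frac38>1$, we have $\|\theta_\lambda\|_\phi+\|u_\lambda\|_{L^2(B_2)}\les\eps$. This term is therefore $O(\sqrt\eps\,\cD)$, which proves \eqref{estF}.

\medskip
{\bf Step 3: a Lyapunov functional.} We take $\psi=\phi$ in \eqref{id}. Since $a'\ge V$ and $\eta\le\eta_0$, estimate \eqref{estF} gives, for small $f$,
\[
\frac12\frac{\rm d}{{\rm d}t}X_\phi+\frac14\cD\le0\qquad\text{for a.e. }t\ge t_0 .
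\]
The value $X_\phi(t_0)$ is finite, although it need not be small. By Lemma \ref{lem coer}(i), $X_\phi$ is bounded from below. Therefore
\begin{equation}\label{Dint}
\int_{t_0}^\infty\cD(t)\,{\rm d}t<\infty .
\end{equation}
Since $\fn^2\les\cD$, this and \eqref{near1} prove \eqref{conv2}.

\medskip
{\bf Step 4: convergence.} We finally take $\psi=\jb{(x_1-b)/R}^{-7/4}$, which is admissible in Proposition \ref{prop id}. By Lemma \ref{lem coer}(ii),
\[
X_\psi\approx\int\psi\theta^2\les R\int\phi'\theta^2\le\frac RV\,\cD,
\]
so that $X_\psi\in L^1(t_0,\infty)$. By \eqref{local}, $\ell$ is bounded on $[t_0,\infty)$, and so is $a'$. It then follows from \eqref{id}, \eqref{estR} and \eqref{estF} that $|\frac{\rm d}{{\rm d}t}X_\psi|\le C'\cD$, with $C'$ independent of $t$. By \eqref{Dint}, $X_\psi\in W^{1,1}(t_0,\infty)$, and thus $X_\psi(t)\to0$.

Since $\tn w^2\les\tn\theta^2\les\int\psi\theta^2$, we obtain the last limit in \eqref{conv}. The first two follow from it, because $w=\ell-\lambda e_1+\omega x^\perp$ on $B$.
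\end{proof}

\section{Further comments}\label{sec6}

\paragraph{\em Concerning the smallness of the weight.} In Theorem \ref{thm1}, the front may be taken much faster than the body, which is enough to prove \eqref{mean}. To stay close to the body, the front must be slower than the body, while its speed must remain large compared with $f$. For small $f$ there is room between these two constraints, because $\lambda_*/f\approx|\log f|$. The logarithm of the Stokes paradox is thus what closes the argument. Theorem \ref{thm2} is not expected to hold for large $f$, where vortex shedding is observed.

\bigskip

\paragraph{\em Open problems.} $\phantom{1}$

$\bullet$ For large $f$, \eqref{mean} bounds only the mean vertical velocity. We do not know whether $|\ell(t)|$ remains bounded.

$\bullet$ For a body of general shape and small weight, \eqref{lamb} gives the leading term of the mean velocity, and this term does not depend on the shape. We do not prove convergence to a steady fall in that case. This would require an analysis of the orientation, for which several equilibria are expected.

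$\bullet$ Apart from \eqref{conv2}, we give no rate of convergence. It would be interesting to find the sharp rate for a disk released from rest.

\appendix

\section{Proof of Proposition \ref{prop steady}}\label{app}

Here $\eps=1/|\log\lambda|$. Barrier arguments for the vorticity of steady wakes are classical, see for instance \cite{Clark}. We give the details because we need constants which are uniform in $\lambda$.

\medskip
{\bf Step 1: the drag.} We test \eqref{steady} with $L_{e_1}$, for $R=1/\lambda$. By Theorem \ref{thm FS}, the quantities of Lemma \ref{lem log} satisfy $d\les\sqrt\eps\,\lambda$ and $|\bar u|\les\eps\lambda$. Thus \eqref{log1} gives
\[
\mathfrak f(\lambda)=4\pi\eps\lambda+O(\eps^{3/2}\lambda).
\]
Let now $\lambda_n\to\lambda$. By Theorem \ref{thm FS} and elliptic regularity, a subsequence of $u_{\lambda_n}$ converges locally in $C^2$, up to the boundary, to a solution of \eqref{steady} with finite Dirichlet integral. By uniqueness the limit is $u_\lambda$. Hence $\mathfrak f$ is continuous, and (i) is proved.

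\medskip
{\bf Step 2: the vorticity.} Set $U(y)=\lambda^{-1}u_\lambda(y/\lambda)$ and $\Omega=\curl U$. The function $\Omega$ is odd in $y_2$ and belongs to $L^2$. For $|y|>\lambda$ it satisfies
\[
\mathcal L\Omega:=-\Delta\Omega-\pd_1\Omega+U\cdot\nabla\Omega=0 .
\]
By Theorem \ref{thm FS}, $|U|\les\eps|y|^{-1/2}$ on $\R^2$ and $|U|\les\eps\log(2/|y|)$ on $B$. Interior estimates for the Stokes system give
\[
|\Omega|\les\eps|y|^{-1}\log(2/|y|)\ \text{ for }2\lambda\le|y|\le1,\qquad|\Omega|+|\nabla\Omega|\les\eps|y|^{-1/2}\ \text{ for }|y|\ge1 .
\]
Using the bound on the Dirichlet integral in $B_{2\lambda}$, we deduce that $\int_B|y||\Omega|\les\eps$.

Introduce the parabolic coordinates $s=|y|+y_1$ and $r=|y|-y_1$. They satisfy $sr=y_2^2$, $|\nabla s|^2=2s/|y|$, $|\nabla r|^2=2r/|y|$, and
\[
|y|\,(\Delta+\pd_1)=2s\pd_s^2+(1+s)\pd_s+2r\pd_r^2+(1-r)\pd_r .
\]
Let $k=\frac{12}{25}$ and $\Xi=s^ke^{-ks}(25+r)^{-7/8}$. A direct computation gives
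\[
-|y|\frac{(\Delta+\pd_1)\Xi}\Xi\ge k(1-2k)\Big(s+\frac1s\Big)+4k^2-\frac78-\frac1{25}\ge\frac{12}{625}\Big(s+\frac1s\Big),
\]
while
\[
|y|\frac{|U\cdot\nabla\Xi|}\Xi\les\eps\big(s^{-1/2}+1+s^{1/2}\big)\les\eps\Big(s+\frac1s\Big).
\]
Hence, for small $\lambda$, we have $\mathcal L\Xi\ge0$ in $\{|y|>1,\ y_2>0\}$. The function $\Omega$ vanishes on $\{y_2=0\}$ and at infinity. On the unit circle, $|\Omega|\les\eps|y_2|\les\eps\,\Xi$, because $k\le\frac12$. The maximum principle yields $|\Omega|\les\eps\,\Xi$, and therefore
\begin{equation}\label{vort}
|\Omega(y)|\les\eps\,|y|^{-7/8}e^{-(|y|+y_1)/4}\qquad\text{for }|y|\ge1 .
\end{equation}

\medskip
{\bf Step 3: the velocity.} By \eqref{vort}, $\Omega\in L^{7/4}$. The field $U$ and the Biot--Savart integral of $\Omega$ both belong to $L^{14}$, and their difference is harmonic, so they coincide. Let $\bar z=(z_1,-z_2)$. Since $\Omega$ is odd, we have for $y_2\ge0$
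\[
|U(y)|\les\int_{\{z_2>0\}}\frac{z_2\,|\Omega(z)|}{|y-z|\,|y-\bar z|}\,{\rm d}z .
\]
Let $|y|\ge2$, and let $d(y)$ be the distance from $y$ to the half-line $(-\infty,0]\times\{0\}$. Note that $|y|+y_1\approx d(y)^2/|y|$. We split the integral into three parts.
\begin{itemize}
\item The region $|z|\le1$ contributes $O(\eps|y|^{-2})$.
\item In the region where $|z|\ge1$ and $|y-z|\ge d(y)/2$, the denominator is at least $c\,(d(y)^2+(y_1-z_1)^2)$. By \eqref{vort}, the integral of $z_2|\Omega|$ with respect to $z_2$ is $O(\eps\jb{z_1}^{1/8})$. This region contributes $O(\eps|y|^{1/8}/d(y))$.
\item In the region $|y-z|\le d(y)/2$, we have $z_2\le|y-\bar z|$ and $|\Omega(z)|\les\eps|y|^{-7/8}e^{-cd(y)^2/|y|}$. This region contributes $O(\eps\,d(y)|y|^{-7/8}e^{-cd(y)^2/|y|})$, which is again $O(\eps|y|^{1/8}/d(y))$.
\end{itemize}
We conclude that
\begin{equation}\label{vel}
|U(y)|\les\eps\min\Big(|y|^{-1/2},\ \frac{|y|^{1/8}}{d(y)}\Big)\qquad\text{for }|y|\ge2 .
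\end{equation}
This proves (ii). It also shows that $U\in L^4$, so that $u_\lambda\in\cE$.

\medskip
{\bf Step 4: the scalar unknown.} Let $\vartheta=U_2-HU_1$. For each $y_1$, we have $\|\vartheta(y_1,\cdot)\|_{L^2(\R)}\les\|U(y_1,\cdot)\|_{L^2(\R)}$. We use \eqref{vel}, splitting the integral at $|y_2|=|y_1|^{5/8}$, together with the logarithmic bound near the origin. This gives
\[
\|\vartheta(y_1,\cdot)\|_{L^2(\R)}^2\les\eps^2\jb{y_1}^{-3/8}\qquad\text{for all }y_1\in\R .
\]
In particular, this norm tends to zero as $y_1\to+\infty$. Since $(\pd_1-\Lambda)\vartheta=\Omega$, it follows that
\[
\vartheta(y_1,\cdot)=-\int_{y_1}^\infty e^{-(z_1-y_1)\Lambda}\,\Omega(z_1,\cdot)\,{\rm d}z_1\qquad\text{for }y_1\ge1 .
\]
By \eqref{vort}, $\|\vartheta(y_1,\cdot)\|_{L^2(\R)}\les\eps e^{-y_1/4}$ for $y_1\ge1$. As $\theta_\lambda(x)=\lambda\vartheta(\lambda x)$, this proves (iii). \qed

\end{document}
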